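\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,stmaryrd,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\XX}{\mathsf X}
\newcommand{\YY}{\mathsf Y}
\newcommand{\dist}{\mathsf d}
\newcommand{\mass}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathbf L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\sh}{\mathsf h}
\newcommand{\sg}{\mathsf g}
\newcommand{\st}{\mathsf s}
\newcommand{\se}{\mathsf e}
\newcommand{\bary}{\mathsf b}
\newcommand{\dd}{\mathrm d}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\let\epsilon\varepsilon
\title{Sharp nonembeddability\\ of PI spaces into CAT(0) spaces}
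\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a sharp quantitative form of Cheeger's nonembedding theorem for targets of nonpositive curvature. If a PI space has no Euclidean weak tangent, then its $(1-\epsilon)$-snowflake has distortion at least $c\epsilon^{-1/2}$ in every $\CAT$ space. This matches Assouad's embedding into Hilbert space. The proof rests on a vertical versus horizontal inequality for $\CAT$-valued Sobolev maps, valid on a suitable weak tangent of any PI space. We also obtain its weak-type endpoint for maps of bounded variation.
\end{abstract}

\tableofcontents

\section{Introduction}

Cheeger \cite{Ch} proved that Lipschitz functions on a PI space, that is, a doubling metric measure space with a Poincar\'e inequality, are differentiable almost everywhere. He deduced that PI spaces which are not infinitesimally Euclidean admit no bi-Lipschitz embedding into $\RR^n$. The same holds for Banach targets with the Radon--Nikod\'ym property \cite{CK}. Nonembeddability is one of the motivations for the calculus of maps
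\[
u\colon\XX\to\YY
\]
from a PI space to a metric space. Brena, Nobili and Pasqualetto \cite{BNP} developed this calculus for maps of bounded variation and described such maps through their restrictions to curves. They also proposed to revisit the directional theory of Korevaar and Schoen \cite{KS} for $\CAT$ targets, assuming a Ricci bound on the source. Here we use restrictions to curves to study $\CAT$-valued maps, with no curvature assumption on the source.

\medskip
Our question is \emph{how fast} embeddings must degenerate. Write $c_\YY(M)$ for the infimum of the bi-Lipschitz distortions of embeddings of $M$ into $\YY$. For a doubling metric space, Assouad's construction \cite{As} (see also \cite{LMN}) gives
\begin{equation}\label{eq:assouad}
c_{\ell^2}(\XX,\dist^{1-\epsilon})\le C\epsilon^{-1/2}\qquad\text{for }\epsilon\in(0,1/2].
\end{equation}
In particular, finite subsets of aspect ratio at most $n$ (diameter divided by least distance) embed into $\ell^2$ with distortion $C\sqrt{\log n}$.

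Matching lower bounds are known for particular sources. For Laakso graphs they follow from the quadrilateral inequality \cite{La,LP}. For the Heisenberg group they were proved by Austin, Naor and Tessera \cite{ANT}. Lafforgue and Naor \cite{LN} obtained the sharp rates for uniformly convex Banach targets by means of a `vertical versus horizontal' inequality, and Ryoo \cite{Ry} extended this to nilpotent groups. For $\CAT$ targets, Pauls \cite{Pa} showed that nonabelian Carnot groups do not embed, and Li \cite{Li} gave a lower bound $(\log n)^c$ with an unspecified $c>0$. Bounds for Hilbert targets do not transfer formally to $\CAT$ spaces, which may contain trees and even expanders \cite{Ko}.

\subsection*{Statement of results}

We only require a $(1,2)$-Poincar\'e inequality, so our PI spaces include those of \cite{BNP}. The first result says that nonpositive curvature gives no improvement on \eqref{eq:assouad}.

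\begin{thm}\label{thm:1}
Let $(\XX,\dist,\mass)$ be a PI space none of whose weak tangents is bi-Lipschitz equivalent to a Euclidean space. Then there is $c>0$ with the following properties.
\begin{itemize}
\item[\rm i)] For every $n\ge2$ there is a finite set $F\subseteq\XX$ of aspect ratio at most $n$ such that $c_\YY(F)\ge c\sqrt{\log n}$ for every $\CAT$ space $\YY$.
\item[\rm ii)] For every $\epsilon\in(0,1/2]$ and every $\CAT$ space $\YY$, we have $c_\YY(\XX,\dist^{1-\epsilon})\ge c\epsilon^{-1/2}$.
\end{itemize}
\end{thm}

The hypothesis holds for all nonabelian Carnot groups and for all Ahlfors regular PI spaces of non-integer dimension. The target need not be locally compact, finite-dimensional or geodesically complete.

To prove Theorem \ref{thm:1} we pass to a \emph{linear model} (Definition \ref{def:model}). This is a PI space with a global Cheeger chart $\pi\colon\XX\to\RR^k$ whose coordinate vector fields are divergence-free, and which remains a chart in all rescaled limits. Carnot groups, with the projection on the first layer, are examples. On a linear model $\mass=\int\mass_\xi\,\dd\xi$, where $\mass_\xi$ lives on the fibre $\pi^{-1}(\xi)$. We denote by $V_r(x,\cdot)$ the restriction of $\mass_{\pi(x)}$ to $B_r(x)$, normalized to be a probability.

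\begin{thm}\label{thm:2}
Every PI space has a weak tangent which is a linear model. For every linear model $\XX$ there is $C$ such that the following holds. Let $(\YY,\rho)$ be a complete $\CAT$ space and let $u\colon\XX\to\YY$ be a Borel map with separable range. Suppose that $\rho(u(x),u(y))\le\dist(x,y)(g(x)+g(y))$ for $x,y$ outside a null set. Then
\begin{equation}\label{eq:main}
\int_0^\infty\!\!\int_\XX\int\rho^2(u(x),u(x'))\,V_r(x,\dd x')\,\dd\mass(x)\,\frac{\dd r}{r^3}\le C\int_\XX g^2\,\dd\mass .
\end{equation}
\end{thm}

This fails for general metric targets, as one sees by cutting off the identity map of the Heisenberg group. Combining it with the pointwise estimates of \cite{BNP}, we get an endpoint statement.

\begin{thm}\label{thm:3}
Let $\XX$ be a linear model with a global $(1,1)$-Poincar\'e inequality, let $(\YY,\rho,\bar y)$ be a pointed complete separable $\CAT$ space, and let $u\in\mathrm{BV}(\XX,\YY_{\bar y})$ in the sense of \cite{BNP}. Set
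\[
\mathcal Su(x):=\bigg(\int_0^\infty\Big(\int\rho(u(x),u(x'))\,V_r(x,\dd x')\Big)^2\frac{\dd r}{r^3}\bigg)^{1/2}.
\]
Then $\mass(\{\mathcal Su>\lambda\})\le C|\mathrm Du|(\XX)/\lambda$ for all $\lambda>0$, with $C$ depending only on the model.
\end{thm}

We outline the proof of \eqref{eq:main}. A linear model carries a stationary family of curves lifting the straight lines of $\RR^k$. As in \cite{Li}, a telescoping argument shows that their images are nearly geodesic, with square-summable errors. To estimate $\rho(u(x),u(x'))$ we study the function
\[
y\mapsto\rho^2(u(x'),u(y))-\rho^2(u(x),u(y)).
\]
For a Hilbert target it is automatically nearly affine along our curves. For a $\CAT$ target it is not, and the main difficulty is to show that the effect of curvature is small \emph{compared with the left-hand side of \eqref{eq:main}}. This is Proposition \ref{prop:affine}. We then deduce that the function is nearly harmonic, and use the fact that the heat kernel varies slowly along fibres.

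The constants are not effective, because Lemma \ref{lem:diff} is proved by compactness. The passage to a weak tangent also leaves the location and scale of the sets $F$ unspecified.

\section{Preliminaries}

\subsection{PI spaces and weak tangents}

A \emph{PI space} is a complete metric measure space with full support and more than one point, which is uniformly locally doubling and supports a weak local $(1,2)$-Poincar\'e inequality. It is \emph{global} if the constants do not depend on the radius. A \emph{rescaled limit} is a pointed measured Gromov--Hausdorff limit of spaces $(\XX,\dist/r_n,\mass/\mass(B_{r_n}(x_n)),x_n)$. It is a \emph{weak tangent} if $r_n\to0$. By a diagonal argument, rescaled limits of weak tangents are weak tangents. We use the following known facts.

\begin{itemize}
\item[(F1)] Weak tangents of a PI space are unbounded global PI spaces with uniform constants. Along a convergent sequence of uniformly PI spaces, functions locally bounded in $W^{1,2}$ subconverge in $L^2_{\rm loc}$ to a function in $W^{1,2}_{\rm loc}$. See \cite{Ch,HKST}; the last assertion follows by discrete convolution.
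\item[(F2)] A PI space has a measurable cotangent bundle whose rank is bounded in terms of the PI constants, and the differential $\dd$ is a closed operator on $L^2$ \cite{Ch}. A \emph{vector field} is a section of the dual bundle. Every local metric $1$-current with mass at most $C\mass$ has the form $T(f,f')=\int f\,\dd f'(Z)\,\dd\mass$ for a bounded vector field $Z$ \cite{Sc1}.
\item[(F3)] On a global PI space, a strongly local regular Dirichlet form with energy density comparable to $|\dd f|^2$ is conservative. Its heat kernel is continuous and has two-sided Gaussian bounds, and its time derivative has a Gaussian upper bound \cite{St1}.
\item[(F4)] An $L$-Lipschitz map from a subset of a doubling metric space to a complete $\CAT$ space has a $CL$-Lipschitz extension, where $C$ depends only on the doubling constant \cite{LS}.
\end{itemize}

\subsection{Inequalities in CAT(0) spaces}

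Let $(\YY,\rho)$ be a complete $\CAT$ space. Put $K:=\rho^2$ and let $[p,p']_\lambda$, $\lambda\in[0,1]$, be the geodesic from $p$ to $p'$. The distance between two geodesics is convex, and
\begin{equation}\label{eq:npc}
K(q,[p,p']_\lambda)\le(1-\lambda)K(q,p)+\lambda K(q,p')-\lambda(1-\lambda)K(p,p').
\end{equation}
We identify points with Dirac masses. For signed measures $\phi,\phi'$ of total mass zero we set $\la\phi,\phi'\ra:=-\frac12\iint K\,\dd\phi\,\dd\phi'$. This form is bilinear and symmetric, but in general not positive. Reshetnyak's quadrilateral comparison gives (see \cite{KS,BN})
\begin{equation}\label{eq:cs}
|\la p-p',q-q'\ra|\le\rho(p,p')\rho(q,q').
\end{equation}
A probability $\mu$ with finite second moment has a barycentre $\bary$, which satisfies \cite{St2}
\begin{equation}\label{eq:var}
\int K(q,\cdot)\,\dd\mu\ge\int K(\bary,\cdot)\,\dd\mu+K(q,\bary)\qquad\text{for all }q\in\YY.
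\end{equation}
We measure the failure of $z$ to be the midpoint of $p,p'$ by
\[
\st(p,z,p'):=2K(p,z)+2K(z,p')-K(p,p')=\la p+p'-2z,p+p'-2z\ra .
\]

\begin{lem}\label{lem:cat}
Let $\st=\st(p,z,p')$, $\phi=p+p'-2z$ and $o=[p,p']_{1/2}$. For all $q,q'\in\YY$:
\begin{itemize}
\item[\rm i)] $4K(z,o)\le\st$ and $K(q,p)+K(q,p')\ge K(z,p)+K(z,p')-\st/2$;
\item[\rm ii)] $\la\phi,q-z\ra\le\st/4+\sqrt\st\,\rho(q,z)$;
\item[\rm iii)] $\sqrt{\st(q,z,q')}\le\sqrt\st+\rho(p,q)+\rho(p',q')$;
\item[\rm iv)] $\la q-z,[z,p]_\lambda-z\ra\ge\lambda\la q-z,p-z\ra$ for $\lambda\in[0,1]$.
\end{itemize}
\end{lem}
\begin{proof}
Items i) and iv) follow directly from \eqref{eq:npc}. The function
\[
\Theta(q):=K(q,p)+K(q,p')-2K(q,o)-\tfrac12K(p,p')
\]
is nonnegative, vanishes at $p,p'$, and satisfies $\Theta(z)\le\st/2$. For every $w\in\YY$, by \eqref{eq:cs} and i),
\[
\la\phi,q-w\ra=\tfrac12(\Theta(w)-\Theta(q))+2\la o-z,q-w\ra\le\tfrac12\Theta(w)+\sqrt\st\,\rho(q,w).
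\]
Taking $w=z$ gives ii). For iii), expand the square of $\phi+(q-p)+(q'-p')$, and use \eqref{eq:cs} and the cases $w=p,p'$.
\end{proof}

\section{Linear models}

Blow-ups of charts and of vector fields were studied in \cite{Ch,CKS,Sc2}. In particular, families of lines in blow-ups appear in \cite{CKS}, and iterated blow-ups are used in \cite{Sc2} to stabilize the dimension. This section puts these ideas in the form we need.

\subsection{Existence}

A \emph{frame of rank $k\ge1$} consists of a Lipschitz map $\pi\colon\XX\to\RR^k$ and bounded vector fields $Z_1,\dots,Z_k$ such that $\dd\pi_j(Z_i)=\delta_{ij}$ and $\int\dd f(Z_i)\,\dd\mass=0$ for all compactly supported Lipschitz $f$.

Frames pass to rescaled limits. To see this, realize the convergence in a common proper space. The rescaled and recentred maps $\pi^n$, suitably extended, subconverge locally uniformly. The associated currents $T^n_i$ have no boundary and have mass at most $C\mass_n$, so they subconverge by compactness of locally normal currents \cite{Lang}. The limits are bounded vector fields by (F2). Finally, $T_i^n(f,\pi_j^n)=-T_i^n(\pi_j^n,f)$ converges, so the relations $\dd\pi_j(Z_i)=\delta_{ij}$ persist.

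\begin{defn}\label{def:model}
A \emph{linear model} is an unbounded global PI space with a frame of rank $k$, such that the cotangent bundle of every rescaled limit has rank at most $k$ almost everywhere.
\end{defn}

On a linear model and on each of its rescaled limits, the $\dd\pi_j$ form a basis almost everywhere. Hence $\nabla f:=(\dd f(Z_i))_{i=1}^k$ satisfies $\dd f=\nabla f\cdot\dd\pi$, and $|\nabla f|$ is comparable to $|\dd f|$.

\begin{prop}\label{prop:exist}
Every PI space has a weak tangent which is a linear model.
\end{prop}
\begin{proof}
By (F1) and (F2), there is a largest $k\ge1$ for which some weak tangent has a chart $(U,\pi)$ of dimension $k$ and positive measure. We work on this weak tangent. Since $\dd$ is closed, the vector fields with divergence in $L^2$ are dense in the $L^2$ vector fields. We can thus choose $k$ of them so that the matrix $(\dd\pi_j(Z_i))$ is invertible on a set of positive measure. In this set, take a Lebesgue point $x$ of the matrix, of $|Z_i|$ and of $|\operatorname{div}Z_i|$. After a constant linear change of the $Z_i$, the matrix is the identity at $x$.

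Now blow up at $x$. The masses of the rescaled currents are asymptotically at most $C\mass_n$, and the masses of their boundaries tend locally to zero. The compactness argument above gives a frame of rank $k$ on the limit. By maximality of $k$, the limit is a linear model.
\end{proof}

From now on $\XX$ is a linear model. Constants $c,C$ may depend on it, and further dependences are indicated by subscripts.

\subsection{Heat kernel, fibres and lines}

Let $\Delta$ be the generator of the form $\int|\nabla f|^2\,\dd\mass$. We index the heat semigroup by length, setting $H_r:=e^{r^2\Delta/2}$. By (F3), its kernel $\sh_r$ satisfies
\begin{equation}\label{eq:gauss}
\frac{c\,e^{-C\dist^2(x,y)/r^2}}{\mass(B_r(x))}\le\sh_r(x,y),\qquad
\sh_r(x,y)+r^2|\Delta\sh_r(x,y)|\le\frac{C\,e^{-c\dist^2(x,y)/r^2}}{\mass(B_r(x))}.
\end{equation}
The $\pi_j$ are harmonic with orthonormal gradients. Hence $\Delta e^{i\xi\cdot\pi}=-|\xi|^2e^{i\xi\cdot\pi}$ and, by conservativeness, $H_re^{i\xi\cdot\pi}=e^{-r^2|\xi|^2/2}e^{i\xi\cdot\pi}$. Thus $\pi$ maps $H_r(x,\cdot)$ to the measure with density $\sg_r(\cdot-\pi x)$, where $\sg_r$ is the centred Gaussian density of covariance $r^2I$.

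\medskip\noindent\textbf{Fibres.} It follows that we can disintegrate $\mass=\int\mass_\xi\,\dd\xi$, and that for almost every $\xi$
\begin{equation}\label{eq:fibre}
\int\sh_r(x,y)\,\dd\mass_\xi(y)=\sg_r(\xi-\pi x)\qquad\text{for all }x\in\XX,\ r>0.
\end{equation}
Here one first treats a countable dense set of pairs $(x,r)$, and then uses continuity and domination by a heat kernel of larger scale. We discard the exceptional fibres. If $\pi x=\xi$, then
\begin{equation}\label{eq:fibvol}
c\,r^{-k}\mass(B_r(x))\le\mass_\xi(B_r(x))\le Cr^{-k}\mass(B_r(x)).
\end{equation}
The upper bound follows at once from \eqref{eq:gauss} and \eqref{eq:fibre}. For the lower bound, the estimate $\dist^2\sh_r\le Cr^2\sh_{Cr}$ shows that half of the integral in \eqref{eq:fibre} comes from a ball $B_{Cr}(x)$, and we conclude by doubling. In particular, the fibre measures are uniformly doubling.

\medskip\noindent\textbf{Lines.} A \emph{line of velocity $\alpha\in\RR^k$} is a $C_0|\alpha|$-Lipschitz curve $\gamma\colon\RR\to\XX$ with $\pi\gamma_t=\pi\gamma_0+t\alpha$. The constant $C_0$ is given by the next lemma.

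\begin{lem}\label{lem:lines}
There is a measure $\LL$ on lines, invariant under time shifts and time reversal, under which $(\alpha,\gamma_0)$ has law $\sg_1\dd\alpha\otimes\mass$. It is obtained by running lines of unit velocity at an independent speed $|\alpha|$.
\end{lem}
\begin{proof}
Choose $e$ uniformly on the unit sphere. For $\lambda>0$, the kernels
\[
\sh_{\sqrt{t/\lambda}}(x,y)\exp\big(\lambda e\cdot(\pi y-\pi x)-\lambda t/2\big),\qquad t>0,
\]
form a doubly stochastic semigroup whose adjoint corresponds to $-e$. Consider the associated $\mass$-stationary Markov process. Its $\pi$-increments are Gaussian with mean $te$ and covariance $(t/\lambda)I$. By \eqref{eq:gauss}, for $C_0$ large, the probability of moving more than $C_0t$ in time $t$ tends to zero as $\lambda\to\infty$, uniformly in the starting point. The distributions at rational times, taken jointly with $e$, therefore subconverge. The limit lives on lines of velocity $e$ and has the stated invariances. It remains to randomize the speed.
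\end{proof}

By density and properness, the lemma implies
\begin{equation}\label{eq:lift}
\dist(x,\pi^{-1}(\xi))\le C_0|\xi-\pi x|\qquad\text{for all }x\in\XX,\ \xi\in\RR^k.
\end{equation}
We write $A_t(x,\cdot)$ for the law of $\gamma_t$ given $\gamma_0=x$. It is a symmetric Markov kernel.

\medskip\noindent\textbf{Configurations.} We use probabilistic language for $\sigma$-finite measures, and write $\EE$ for integration. A \emph{configuration} starts from a point of law $\mass$ and finitely many independent standard Gaussian vectors. New points are drawn from an existing point $x$ by the following conditionally independent moves of size $t$.
\begin{itemize}
\item Draw a line from $\LL$, conditioned on $\gamma_0=x$ and on its velocity $\alpha$, and take points $\gamma_s$ with $|s|\le t$.
\item Draw a point from $H_t^\alpha(x,\dd y):=\sh_t(x,y)\,\mass_{\pi x+t\alpha}(\dd y)/\sg_t(t\alpha)$. The Gaussian average of $H_t^\alpha$ is $H_t$, and its adjoint is $H_t^{-\alpha}$.
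\item Draw a point from a kernel which stays in $B_t(x)\cap\pi^{-1}(\pi x)$ and maps $\mass$ to a measure at most $C\mass$. By \eqref{eq:fibvol}, $V_t$ is such a kernel.
\end{itemize}
Each $\alpha$ is a standard Gaussian linear combination of the given vectors, and may be used in several moves.

A random pair $(y,y')$ is \emph{vertical} if $\pi y=\pi y'$. It is \emph{tame at scale $t$} if, for every $p$, both marginals of its law weighted by $(1+\dist(y,y')/t)^p$ are at most $C_p\mass$.

Two points of a configuration joined by moves of size at most $t$ form a tame pair at scale $t$. The constants depend on the number of moves in the configuration but not on their sizes. The same holds after weighting by a polynomial in the Gaussian vectors. Indeed, once these vectors are fixed, the first two moves preserve $\mass$, and their $p$-th displacement moments, forwards and backwards, are at most $C_p(1+|\alpha|)^pt^p$. For the second move this follows from the bound $H_t^\alpha(x,\XX\setminus B_{\lambda t}(x))\le Ce^{|\alpha|^2/2-c\lambda^2}$, a consequence of \eqref{eq:gauss} and \eqref{eq:fibre}.

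\subsection{Uniform differentiability}

This is where the condition on rescaled limits is used.

\begin{lem}\label{lem:diff}
Let $(y,y')$ be tame at scale $t\le r$, and let $w>0$ satisfy $w(x')\le(1+\dist(x,x')/r)^pw(x)$ for all $x,x'$. For every $\psi$ in the domain of $\Delta$,
\begin{multline*}
\EE\Big[\Big(t^{-2}\big|\psi(y')-\psi(y)-\nabla\psi(y)\cdot(\pi y'-\pi y)\big|^2+|\nabla\psi(y')-\nabla\psi(y)|^2\Big)w(y)\Big]\\
\le\omega(t/r)\int\big(r^{-2}\psi^2+r^2|\Delta\psi|^2\big)w\,\dd\mass .
\end{multline*}
Here $\omega$ is bounded, $\omega(0+)=0$, and $\omega$ depends only on the model, on $p$ and on the tameness constants.
\end{lem}
\begin{proof}
\textbf{Step 1.} We show that, for every ball $B$ of radius $r$,
\begin{equation}\label{eq:osc}
\int_B\inf_{\xi\in\RR^k}\fint_{B_t(x)}|\nabla\psi-\xi|^2\,\dd\mass\,\dd\mass(x)\le\omega_0(t/r)\int_{10B}\big(r^{-2}\psi^2+r^2|\Delta\psi|^2\big)\,\dd\mass,
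\end{equation}
with $\omega_0(0+)=0$. Caccioppoli's inequality gives this with a constant in place of $\omega_0$. Suppose that there are counterexamples $\psi_n$ with $t_n/r_n\to0$. Rescale so that $r=\mass(B)=1$ and the integral on the right is $1$. Along a subsequence the spaces and frames converge, and by (F1) $\psi_n\to\psi$ in $L^2(4B)$ with $\psi\in W^{1,2}(4B)$.

Take a maximal $\delta$-separated set $(x_i)$ in the limit ball $2B$. In the limit space $\pi$ is still a chart. The Poincar\'e inequality therefore gives functions $\ell_i=c_i+\xi_i\cdot\pi$ with
\[
\sum_i\int_{B_{8\delta}(x_i)}|\psi-\ell_i|^2\le C\delta^2\sum_i\int_{B_{C\delta}(x_i)}|\nabla\psi-\xi_i|^2=o(\delta^2)\qquad\text{as }\delta\to0.
\]
The functions $c_i+\xi_i\cdot\pi^n$ are harmonic on the approximating spaces. By Caccioppoli's inequality, for points $x_i^n\to x_i$,
\[
\limsup_n\sum_i\int_{B_{3\delta}(x_i^n)}|\nabla\psi_n-\xi_i|^2\le o(1)+C\delta^2.
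\]
For large $n$ this sum controls the left-hand side of \eqref{eq:osc}. Letting $\delta\to0$ gives a contradiction.

\medskip\noindent\textbf{Step 2.} Split the pairs according to the least $s=2^jt$, $j\ge0$, with $\dist(y,y')\le s$. The marginals of each part are at most $C_q(t/s)^q\mass$ for every $q$. If $s\le cr$, cover $\XX$ by balls of radius $s$ with bounded overlap. On each enlarged ball, subtract from $\psi$ a function $c_i+\xi_i\cdot\pi$, which does not change the integrand. By the Poincar\'e inequality and \eqref{eq:osc}, this part contributes at most $C(t/s)^2\omega_0(Cs/r)$ times the weighted integral in the statement. For $s>cr$, estimate each term separately and use Caccioppoli's inequality. With $q$ large, these parts contribute at most $Ct/r$ times the same integral. Summing over $j$ proves the lemma.
\end{proof}

\section{The vertical inequality}

\subsection{Technical lemmas}

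Fix $u$ as in Theorem \ref{thm:2}, with $\cE:=\int g^2\,\dd\mass<\infty$. \emph{Inside $\rho$, $K$, $\st$, $\la\cdot,\cdot\ra$ and $[\cdot,\cdot]_\lambda$, a point of $\XX$ stands for its image under $u$.} Put
\[
\sigma_r^2(x):=\int K(x,x')\,V_r(x,\dd x'),\qquad\Sigma_r^2:=\sum_{j\ge0}8^{-j}\sigma_{2^jr}^2 .
\]
Fix $0<r_-<r_+<\infty$. For a random variable $F$ on a configuration whose sizes are fixed multiples of $r$, define
\[
\llbracket F\rrbracket:=\int_{r_-}^{r_+}\EE[F]\,\frac{\dd r}{r^3},\qquad\cV:=\llbracket\sigma_r^2(x)\rrbracket\quad\text{where $x$ has law }\mass.
\]
Every tame pair at scale $r$ satisfies $\EE K(y,y')\le Cr^2\cE$, so $\cV<\infty$. We must show that $\cV\le C\cE$.

We write
\[
F\preceq\theta\qquad\text{if}\qquad\llbracket F\rrbracket\le\theta\cV+C'\cE .
\]
The constant $C'$ may depend on $\theta$ and on all parameters of the configuration, but not on $u$, $\YY$ or $r_\pm$. We call $F$ \emph{negligible} if $|F|\preceq\theta$ for every $\theta>0$. By Young's inequality, $F^2\preceq\theta_1$ and $G^2\preceq\theta_2$ imply $|FG|\preceq\sqrt{\theta_1\theta_2}$ when $\theta_i>0$. In particular, $FG$ is negligible if $F^2$ is negligible and $G^2\preceq\theta$ for some $\theta$.

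All our telescoping is contained in the following change of variables. If $|\kappa(r)|\le Cr^2\cE$ for all $r$, then
\begin{equation}\label{eq:shift}
\Big|\int_{r_-}^{r_+}\big(\kappa(\lambda r)-\lambda^2\kappa(r)\big)\frac{\dd r}{r^3}\Big|\le C\lambda^2|\log\lambda|\,\cE .
\end{equation}

\begin{lem}\label{lem:basic}
The following hold.
\begin{itemize}
\item[\rm i)] We have $\Sigma_{\lambda r}^2\preceq2\lambda^2$. A vertical pair which is tame at scale $\lambda r$ satisfies $K(y,y')\preceq C\lambda^2$.
\item[\rm ii)] Let $\gamma$ have law $\LL$ and let $t$ be a fixed multiple of $r$. Then $\st(\gamma_{-t},\gamma_0,\gamma_t)\preceq0$ and $K(\gamma_{\lambda t},[\gamma_0,\gamma_t]_\lambda)\preceq0$, uniformly in $\lambda\in[0,1]$.
\end{itemize}
\end{lem}
\begin{proof}
If $(y,y')$ is vertical and $\dist(y,y')\le t$, the triangle inequality and \eqref{eq:fibvol} give $K(y,y')\le2\sigma_t^2(y)+C\sigma_{2t}^2(y')$. Hence every vertical pair satisfies
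\begin{equation}\label{eq:point}
K(y,y')\le C(1+\dist(y,y')/t)^3\big(\Sigma_t^2(y)+\Sigma_t^2(y')\big).
\end{equation}
Together with \eqref{eq:shift}, this proves i). Let $\se(t):=\EE K(\gamma_0,\gamma_t)$. By stationarity and \eqref{eq:npc}, the expectations in ii) are bounded by
\[
4\se(t)-\se(2t)\qquad\text{and}\qquad(1-\lambda)\se(\lambda t)+\lambda\se((1-\lambda)t)-\lambda(1-\lambda)\se(t).
\]
Both expressions vanish for a multiple of $t^2$, so \eqref{eq:shift} applies.
\end{proof}

The next lemma is a first bound on the effect of curvature. Comparisons between the energies of different numbers of steps of a random walk were used for $\CAT$ targets in \cite{IKN}.

\begin{lem}\label{lem:apriori}
Let $F_z(q):=\int K(q,y)\,H_r(z,\dd y)$. If $\gamma$ has law $\LL$ and $z=\gamma_0$, then
\[
F_z(\gamma_r)-F_z(z)-K(z,\gamma_r)\preceq C.
\]
\end{lem}
\begin{proof}
Let $\bary_z$ be the barycentre of $u_*H_r(z,\cdot)$. By \eqref{eq:var},
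\[
E_z(q):=F_z(q)-F_z(\bary_z)-K(q,\bary_z)\ge0,\qquad\Gamma(z):=F_z(z)-F_z(\bary_z)\ge K(z,\bary_z).
\]
Let $\alpha$ be the velocity of $\gamma$, draw $y$ from $H_r^\alpha(z,\cdot)$, and put $U(z):=\EE[\rho(y,\gamma_r)\mid z]$. Then $U^2\preceq C$.

\medskip\noindent\textbf{Step 1.} Define $F_z'$ like $F_z$, with $A_r$ in place of $H_r$. By \eqref{eq:cs}, $F_z-F_z'$ is $2U(z)$-Lipschitz. By time reversal and Lemma \ref{lem:cat} i),
\[
\Gamma\le F_z'(z)-F_z'(\bary_z)+2U\sqrt\Gamma\le\tfrac14\EE[\st(\gamma_{-r},z,\gamma_r)\mid z]+2U\sqrt\Gamma .
\]
Thus $\Gamma\preceq C$. Put $\kappa(r):=\EE F_z(z)$. Symmetry and the semigroup law give $\EE E_z(y)=\kappa(\sqrt2r)-2\kappa(r)+2\EE\Gamma$. By \eqref{eq:shift}, $E_z(y)\preceq C$.

\medskip\noindent\textbf{Step 2.} Draw $z'$ from $H_r^{-\alpha}(\gamma_r,\cdot)$. The pair $(z,z')$ is vertical, and $(z',\gamma_r)$ has the same law as $(z,y)$. We have the identity
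\[
E_z(\gamma_r)+E_{z'}(y)=E_z(y)+E_{z'}(\gamma_r)-2\big\la\gamma_r-y,\ H_r(z,\cdot)-H_r(z',\cdot)-\bary_z+\bary_{z'}\big\ra .
\]
Couple the two heat measures vertically, using a common new Gaussian vector. By \eqref{eq:cs}, Lemma \ref{lem:basic} and $\Gamma\preceq C$, the last term is $\preceq C$. Since $E_{z'}(y)\ge0$, we get $E_z(\gamma_r)\preceq C$.

Finally, the conditional expectation given $z$ of the quantity in the statement is
\[
\EE[E_z(\gamma_r)\mid z]-\Gamma+F_z'(\bary_z)-F_z'(z),
\]
and $F_z'(\bary_z)-F_z'(z)\le-\Gamma+2U\sqrt\Gamma\le U^2$.
\end{proof}

We now test a short piece of a line against two distant points. It is essential that the bound does not depend on how distant they are.

\begin{lem}\label{lem:far}
Let $R=Nr$ with $N\in\mathbb N$, and let $M\ge1$. Consider a line $\zeta$ of velocity $\beta$ and points $a,b$, distributed according to
\[
\frac{R^k}{\mass(B_R(\zeta_0))^2}\,\mass_{\pi\zeta_0+\eta}(\dd a)\,\mass_{\pi\zeta_0-\eta}(\dd b)\,\dd\eta\,\LL(\dd\zeta),
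\]
restricted to $|\beta|\le M$ and $a,b\in B_{MR}(\zeta_0)$. Put
\[
S:=-\la a+b-2\zeta_0,\ \zeta_r+\zeta_{-r}-2\zeta_0\ra .
\]
Then $S^+\preceq C_M$, with $C_M$ independent of $N$.
\end{lem}
\begin{proof}
Let $\zeta$ have law $\LL$ and choose an independent integer $j$ with probability $(N-|j|)^+/N^2$. Using a new Gaussian vector $\alpha$, draw $a$ from $H_R^\alpha(\zeta_{jr},\cdot)$ and $b$ from $H_R^{-\alpha}(\zeta_{-jr},\cdot)$. Set $\eta=jr\beta+R\alpha$. Given $\zeta$ and $j$, the density of $(\eta,a,b)$ is
\[
\sh_R(\zeta_{jr},a)\,\sh_R(\zeta_{-jr},b)/\sg_R(\eta-jr\beta).
\]
By \eqref{eq:gauss}, this configuration dominates $c_M$ times the one in the statement. So we may work with it.

Let $\kappa(t):=\EE\int K(y,\zeta_t)\,H_R(\zeta_0,\dd y)$, an even function of $t$. Stationarity and summation by parts give
\begin{align*}
\EE S&=\sum_j\frac{(N-|j|)^+}{N^2}\big(\kappa((j+1)r)+\kappa((j-1)r)-2\kappa(jr)\big)-2\se(r)\\
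&=\frac2{N^2}\big(\kappa(R)-\kappa(0)\big)-2\se(r)\le\frac2{N^2}\big(\kappa(R)-\kappa(0)-\se(R)\big),
\end{align*}
because $\se(R)\le N^2\se(r)$. By Lemma \ref{lem:apriori} and \eqref{eq:shift}, $S\preceq C$.

It remains to show that $S^-$ is negligible. Write $z=\zeta_0$ and $o=[\zeta_{-r},\zeta_r]_{1/2}$. By \eqref{eq:npc},
\[
S\ge K(a,o)+K(b,o)-K(a,z)-K(b,z)-\tfrac12\st(\zeta_{-r},z,\zeta_r).
\]
For fixed $j$, put $R'=\sqrt{R^2+j^2r^2}$ and draw a line $\gamma$ through $z$ with the standard Gaussian velocity $\eta/R'$. By \eqref{eq:cs} and Lemma \ref{lem:cat} i), the sum of the first four terms is at least
\[
-\tfrac12\st(\gamma_{-R'},z,\gamma_{R'})-2\rho(o,z)\big(\rho(a,\gamma_{R'})+\rho(b,\gamma_{-R'})\big).
\]
The last two pairs are vertical and tame, so Lemma \ref{lem:basic} concludes the proof.
\end{proof}

\subsection{Affinity along lines}

\begin{prop}\label{prop:affine}
Let $(x,x')$ have law $V_r(x,\dd x')\mass(\dd x)$. Let $t_0,t_2\in[-r,r]$ be fixed multiples of $r$, let $t_1=(1-\mu)t_0+\mu t_2$ with $\mu\in[0,1]$, and put
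\[
\phi(\gamma):=\gamma_{t_1}-(1-\mu)\gamma_{t_0}-\mu\gamma_{t_2}.
\]
Let $q$ be a weight such that, for every $p$ and every line $\gamma$ of velocity $\alpha$,
\[
|q(x,\gamma)|\le C_p(1+|\alpha|)^p(1+\dist(x,\gamma_0)/r)^{-p}/\mass(B_r(x)).
\]
Then $\int|q(x,\gamma)|\,|\la x-x',\phi(\gamma)\ra|\,\LL(\dd\gamma)$ is negligible.
\end{prop}
\begin{proof}
In Steps 1--4 we take
\[
q=\mathbf1_{\{|\alpha|\le1,\ \dist(x,\gamma_0)\le r\}}/\mass(B_r(x)),
\]
and allow $x'$ to be drawn from $V_\tau(x,\cdot)$ for any $\tau\le r$. The estimates will be uniform in $\tau/r$ and $t_i/r$. All configurations are restricted to $|\alpha|\le1$.

Fix $\epsilon\in(0,1/9)$ and $\delta\le\sqrt\epsilon$ with $1/\delta\in\mathbb N$. We use the three scales $r$, $\ell=r/\sqrt\epsilon$ and $R=Nr$, where the large integer $N$ will be chosen in Step 2. Set $\lambda=\ell/R$.

\medskip\noindent\textbf{Step 1: a comparison geodesic.} Let $\gamma$ have law $\LL$ and $z=\gamma_0$. Draw $a$ from $V_{\epsilon R}(\gamma_R,\cdot)$ and $b$ from $V_{\epsilon R}(\gamma_{-R},\cdot)$. Let $c\colon[-\ell,\ell]\to\YY$ be the geodesic from $b':=[z,b]_\lambda$ to $a':=[z,a]_\lambda$. By convexity,
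\[
\rho(a',\gamma_\ell)\le\lambda\rho(a,\gamma_R)+\rho([z,\gamma_R]_\lambda,\gamma_\ell),
\]
and similarly for $b'$. Since $(\lambda\epsilon N)^2=\epsilon$, Lemma \ref{lem:basic}, convexity and Lemma \ref{lem:cat} iii) give
\begin{equation}\label{eq:close}
K(c_t,\gamma_t)\preceq C\epsilon\quad\text{for }|t|\le\ell,\qquad\st(a',z,b')\preceq C\epsilon .
\end{equation}
We shall bound the nonnegative function
\[
\Theta(p):=K(p,a')+K(p,b')-2K(p,c_0)-\tfrac12K(a',b').
\]

The purpose of perturbing the endpoints is that $(z,a,b)$ has a density $w$ with respect to
\[
\mass_{\pi z+\eta}(\dd a)\,\mass_{\pi z-\eta}(\dd b)\,\dd\eta\,\mass(\dd z)=2^{-k}\,\mass_{(\pi a+\pi b)/2}(\dd z)\,\mass(\dd a)\,\mass(\dd b).
\]
By \eqref{eq:fibvol},
\begin{equation}\label{eq:dens}
w(z,a,b)\le C_\epsilon R^k\mass(B_R(a))^{-2}\,\mathbf1_{\{z,b\in B_{CR}(a)\}}.
\end{equation}

\medskip\noindent\textbf{Step 2: moving the centre in its fibre.} Put $F:=K(\cdot,a)+K(\cdot,b)$. We construct a random point $\bar z$ in the fibre of $z$, spread at scale $r$, such that
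\begin{equation}\label{eq:exch}
F(\bar z)-F(z)\preceq C\delta N.
\end{equation}
Consider the Markov kernel
\[
W_t(y,\dd y'):=\frac{\mathbf1_{\{\dist(y,y')<t\}}\,\mass_{\pi y}(\dd y')}{2\mass_{\pi y}(B_t(y))+2\mass_{\pi y}(B_t(y'))}+\theta_t(y)\delta_y(\dd y'),
\]
where $\theta_t\ge1/2$ is the missing mass. On $L^2$ of each fibre it is self-adjoint with spectrum in $[0,1]$. Therefore
\begin{equation}\label{eq:lazy}
\iint|v(y)-v(y')|^2\,W_t(y,\dd y')\,\mass_\xi(\dd y)\le2\big(\|v\|^2-\|W_tv\|^2\big).
\end{equation}
Let $C_1:=2+2C_0\mathrm{Lip}(\pi)$. Take large integers $N_0,J$, and put $N_j:=N_0\delta^{j-J}$ for $1\le j\le J$. Starting from $z_0=z$, draw $z_j$ from $W_{2C_1R/N_j}(z_{j-1},\cdot)$. The first $j$ moves together preserve $\mass$ and have range at most $3C_1R/N_j$, so they count as a single move.

The density $w_j$ of $(z_j,a,b)$ is obtained by applying these kernels to $w$, and still satisfies \eqref{eq:dens}. Define
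\[
\chi_j:=\Big(1-\frac{w_{j-1}(z_j,a,b)}{w_{j-1}(z_{j-1},a,b)}\Big)^+\in[0,1].
\]
Weighted by $1-\chi_j$, the law of $(z_{j-1},z_j,a,b)$ is symmetric in its first two entries. Hence
\begin{equation}\label{eq:sym}
\EE[F(z_j)-F(z_{j-1})]=\EE[\chi_j(F(z_j)-F(z_{j-1}))].
\end{equation}
Fix $(a,b)$, let $\xi=(\pi a+\pi b)/2$, and sum \eqref{eq:lazy} over $j$. The Cauchy--Schwarz inequality, \eqref{eq:dens} and \eqref{eq:fibvol} give
\[
\sum_j\iint|w_{j-1}(y)-w_{j-1}(y')|\,W_{2C_1R/N_j}(y,\dd y')\,\mass_\xi(\dd y)\le\frac{C_\epsilon\sqrt J}{\mass(B_R(a))}\mathbf1_{\{\dist(a,b)\le CR\}}.
\]
Thus, after weighting by $\sum_j\chi_j$, the laws of $a$ and $b$ are at most $C_\epsilon\sqrt J\,\mass$. Integrate $\sigma_{CR}^2$ against them, and then integrate in $\dd R/R^3$. By the pigeonhole principle and \eqref{eq:shift}, there is $j$ such that, with $N:=N_j$ and $R=Nr$,
\begin{equation}\label{eq:pigeon}
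\chi_j\big(\sigma_{CR}^2(a)+\sigma_{CR}^2(b)\big)\preceq C_\epsilon J^{-1/2}N^2.
\end{equation}
The index $j$ may depend on $u$ and $r_\pm$. This is harmless, since it ranges over a finite set independent of them. We put $\bar z:=z_j$.

Let $y,y'$ lie in the fibre of $z$, and let $\gamma'$ be a line through $y$ of velocity $\alpha$. We have $F(y)-F(y')=2\la y'-y,a+b-2y\ra-2K(y,y')$, and so
\begin{equation}\label{eq:F}
F(y)-F(y')\le2\rho(y,y')\big(\rho(a,\gamma'_R)+\rho(b,\gamma'_{-R})\big)+2\la y'-y,\gamma'_R+\gamma'_{-R}-2y\ra .
\end{equation}
In both applications below, the positive part of the last term is negligible by Lemma \ref{lem:cat} ii).

First take $(y,y')=(z_{j-1},z)$, which is tame at scale $\delta r$. This gives $F(z_{j-1})-F(z)\preceq C\delta N$. Next take $(y,y')=(z_j,z_{j-1})$. Averaging over a fibre ball of radius $\delta R$ around $\gamma'_R$, we get
\[
K(a,\gamma'_R)\le2\sigma_{\delta R}^2(\gamma'_R)+C_\delta\sigma_{CR}^2(a).
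\]
Choose $J$ large in terms of $\epsilon$ and $\delta$. Then \eqref{eq:pigeon} gives $\chi_j^2K(a,\gamma'_R)\preceq C\delta^2N^2$, and likewise for $b$. By \eqref{eq:sym} and \eqref{eq:F}, $F(z_j)-F(z_{j-1})\preceq C\delta N$. This proves \eqref{eq:exch}.

\medskip\noindent\textbf{Step 3: the bound for $\Theta$.} Draw a line $\zeta$ through $\bar z$ with an independent velocity $\beta$, and restrict to $|\beta|\le2\mathrm{Lip}(\pi)$. By independence, \eqref{eq:exch} remains valid. For every $p\in\YY$,
\[
\Theta(p)=-2\la p-z,a'+b'-2z\ra+2K(p,z)-2K(p,c_0)+\tfrac12\st(a',z,b').
\]
Sum over $p=\zeta_{\pm r}$ and apply Lemma \ref{lem:cat} i) and iv):
\[
\Theta(\zeta_r)+\Theta(\zeta_{-r})\le-2\lambda\la\zeta_r+\zeta_{-r}-2z,a+b-2z\ra+\st(\zeta_r,z,\zeta_{-r})+\st(a',z,b').
\]
The last term is controlled by \eqref{eq:close}. The middle term is $\preceq C$, by Lemma \ref{lem:cat} iii) and comparison with a line of velocity $\beta$ through $z$. With $S$ as in Lemma \ref{lem:far}, bilinearity gives
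\begin{multline*}
-\la\zeta_r+\zeta_{-r}-2z,a+b-2z\ra\\
=S+2\la\zeta_r+\zeta_{-r}-2\bar z,z-\bar z\ra+F(\bar z)-F(z)-2K(z,\bar z).
\end{multline*}
Since $w_j$ satisfies \eqref{eq:dens}, Lemma \ref{lem:far} gives $S^+\preceq C_\epsilon$. The second term has negligible positive part by Lemma \ref{lem:cat} ii). Using \eqref{eq:exch}, we obtain
\[
\Theta(\zeta_r)\preceq C(\lambda C_\epsilon+\lambda\delta N+1).
\]
We have $\lambda\delta N\le1$, and we choose $N_0$ so large that $\lambda\le1$ and $\lambda C_\epsilon\le1$. Then $\Theta(\zeta_r)\preceq C$, with $C$ \emph{independent of $\epsilon$}.

Given $(\gamma,a,b)$, the law of $\bar z$ dominates $c\,V_{C_1r}(z,\cdot)$, because $\dist(z,z_{j-1})\le C_1r$. Moreover, $A_r$ maps $\mass_\xi$ to $\sg_r(\pi\,\cdot-\xi)\mass$ for almost every $\xi$. A line from the fibre of $z$ that reaches $B_{2r}(z)$ at time $r$ has velocity at most $2\mathrm{Lip}(\pi)$ and starts in $B_{C_1r}(z)$. By \eqref{eq:fibvol}, the conditional law of $\zeta_r$ thus dominates a fixed multiple of the normalized restriction of $\mass$ to $B_{2r}(z)$.

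Now give $(x,x',\gamma)$ the law $q(x,\gamma)V_\tau(x,\dd x')\mass(\dd x)\LL(\dd\gamma)$, and draw $a,b$ from $\gamma$ as in Step 1. The conditional measures of $x$ and $x'$ are bounded by a fixed multiple of the same normalized restriction. Hence
\begin{equation}\label{eq:theta}
\Theta(x)+\Theta(x')\preceq C.
\end{equation}

\medskip\noindent\textbf{Step 4: the gain.} By \eqref{eq:npc}, the function $\vartheta_p(t):=K(p,c_t)-t^2|\dot c|^2$ is convex, and
\[
\Theta(p)=\vartheta_p(\ell)+\vartheta_p(-\ell)-2\vartheta_p(0)=\int_{-\ell}^\ell(\ell-|t|)\,\vartheta_p''(\dd t).
\]
So $\vartheta_p''([-r,r])\le2\Theta(p)/\ell$, and therefore
\[
|\la x-x',\phi(c)\ra|\le C\frac r\ell\big(\Theta(x)+\Theta(x')\big)\preceq C\sqrt\epsilon .
\]
By \eqref{eq:cs}, replacing $c$ with $\gamma$ costs at most $C\rho(x,x')\sum_i\rho(c_{t_i},\gamma_{t_i})$. This is $\preceq C\sqrt\epsilon$ by \eqref{eq:close}. Since $\epsilon$ is arbitrary, the special case is proved.

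\medskip\noindent\textbf{Step 5: general weights.} Split the integral according to the least $M=2^i\ge1$ with $|\alpha|\le M$ and $\dist(x,\gamma_0)\le Mr$. On this part,
\[
|q|\,\sg_1(\alpha)\le C_pM^{-p}/\mass(B_{Mr}(x))\qquad\text{for every }p.
\]
Reparametrize the lines to have velocity $\alpha/M$, as allowed by Lemma \ref{lem:lines}. Apply the special case at scale $Mr$, with $\tau=r$ and times $Mt_i$. By \eqref{eq:shift}, for any $\theta>0$ this part contributes at most
\[
C_pM^{k+2-p}\big(\theta\cV+C_\theta(1+\log M)\cE\big).
\]
These bounds are summable for $p>k+2$.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The first assertion is Proposition \ref{prop:exist}. Let $(x,x')$ be as in Proposition \ref{prop:affine}, and put
\[
L:=\rho(x,x'),\qquad f(y):=\la x-x',y-x'\ra .
\]
Then $|f(y)-f(y')|\le L\rho(y,y')$ and $\llbracket L^2\rrbracket=\cV$. For fixed multiples $s<r<T$ of $r$, we decompose
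\begin{equation}\label{eq:split}
L^2=f\big|_{x'}^x=(f-H_sf)\big|_{x'}^x+H_Tf\big|_{x'}^x+(H_sf-H_Tf)\big|_{x'}^x .
\end{equation}
We show that each of the three terms is $\preceq1/4$.

We will need to subtract from $f$ a function of $\pi$. Given $t>0$, let $\bar f_t(\xi)$ be the $\mass_\xi$-average of $f$ on the ball of centre $x$ and radius $t+C_0|\xi-\pi x|$. By \eqref{eq:lift}, this ball contains a fibre ball of radius $t$. By \eqref{eq:fibvol}, there is $p_0$, depending only on the model, such that
\begin{equation}\label{eq:tilde}
\tilde f_t:=f-\bar f_t\circ\pi\qquad\text{satisfies}\qquad|\tilde f_t(y)|\le CL(1+\dist(x,y)/t)^{p_0}\Sigma_t(y).
\end{equation}

\medskip\noindent\textbf{Step 1: the first term.} Draw a line $\gamma$ of velocity $\alpha$ through $x$, and draw $y$ from $H_s^\alpha(x,\cdot)$. Then $f(x)-H_sf(x)$ is the conditional expectation of
\[
\la x'-x,y-\gamma_s\ra+\tfrac12\la x'-x,\gamma_s+\gamma_{-s}-2x\ra .
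\]
By \eqref{eq:cs}, Lemma \ref{lem:cat} ii) and Lemma \ref{lem:basic}, this is $\preceq Cs/r$. Exchanging $x$ and $x'$ gives the same bound for $H_sf(x')-f(x')$. We fix $s/r$ small.

\medskip\noindent\textbf{Step 2: the second term.} The measures $H_T(x,\cdot)$ and $H_T(x',\cdot)$ have the same image under $\pi$, so we may replace $f$ with $\tilde f_T$. By \eqref{eq:tilde}, doubling and the Cauchy--Schwarz inequality, the second term is at most $CLG$, where for $p$ large
\[
G^2:=\int|\sh_T(x,y)-\sh_T(x',y)|^2(1+\dist(x,y)/T)^p\,\mass(B_T(y))\,\Sigma_T^2(y)\,\dd\mass(y).
\]
For each $y$, apply Lemma \ref{lem:diff} to $\sh_T(\cdot,y)$ and the vertical pair $(x,x')$. With \eqref{eq:gauss}, this yields
\[
\EE G^2\le C\omega(r/T)(r/T)^2\int\Sigma_T^2\,\dd\mass .
\]
Hence $G^2\preceq C\omega(r/T)$. We fix $T/r$ large.

\medskip\noindent\textbf{Step 3: the third term.} From now on, constants may depend on $s/r$ and $T/r$. Let $\tau^2=(T^2-s^2)/n$ with $n$ large. Then $H_T-H_s$ is a sum of $n$ operators $H_t(H_\tau-I)$ with $t\in[s,T]$. It suffices to prove that, for any $\theta>0$ and all sufficiently small $\tau/r$,
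\begin{equation}\label{eq:goal}
\Big|\int\psi\,(H_\tau-I)f\,\dd\mass\Big|\preceq\theta(\tau/r)^2,
\end{equation}
where $\psi=\sh_t(x,\cdot)$ or $\sh_t(x',\cdot)$, and $t\in[s,T]$. The integral $\int\psi\,(A_\tau-I)f\,\dd\mass$ is negligible by Proposition \ref{prop:affine}. So we only need to compare $H_\tau$ with $A_\tau$.

Fix $(x,x')$. Let $\gamma$ have law $\LL$ and velocity $\alpha$. Put $y=\gamma_0$ and $y_1=\gamma_\tau$, and draw $y_2$ from $H_\tau^\alpha(y,\cdot)$. Denote integration over this configuration by $\EE'$. By symmetry of the two kernels,
\[
2\int\psi\,(H_\tau-A_\tau)f\,\dd\mass=\mathrm I+\mathrm{II},
\]
where
\begin{align*}
\mathrm I&:=\EE'\big[(\psi(y_1)-\psi(y_2))(f(y_1)-f(y))\big],\\
\mathrm{II}&:=\EE'\big[(\psi(y_2)-\psi(y))(f(y_1)-f(y_2))\big].
\end{align*}
Set $w_p(y):=\mass(B_r(x))(1+\dist(x,y)/r)^p$, and fix $p$ so large that $\int w_p(y)^{-1}\dd\mass(x)\le C$. Then
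\[
\Xi^2:=\int\big(\Sigma_r^2+(r/\tau)^2\Sigma_\tau^2\big)w_p^{-1}\,\dd\mass\qquad\text{satisfies}\qquad\Xi^2\preceq C,
\]
with $C$ independent of $\tau/r$. We use the dual norms $\|F\|_\pm^2:=\EE'[F^2w_{p+2p_0}(y)^{\pm1}]$. By \eqref{eq:tilde}, \eqref{eq:point} and tameness,
\begin{equation}\label{eq:minus}
\|\tilde f_r(y)\|_-+\|\tilde f_r(\gamma_r)\|_-+\frac r\tau\|f(y_1)-f(y_2)\|_-\le CL\Xi .
\end{equation}
By \eqref{eq:gauss}, $\|\psi\|_++r^2\|\Delta\psi\|_+\le C$. Below, $o(1)$ refers to $\tau/r\to0$ and is uniform in $x,x',t,r$ and $u$.

In $\mathrm I$, replace $f(y_1)-f(y)$ with $\frac\tau r(f(\gamma_r)-f(y))$. The error is negligible by Proposition \ref{prop:affine}, since the weight $\psi(\gamma_\tau)-H_\tau^\alpha\psi(\gamma_0)$ has the required decay. The pairs $(y_1,\alpha)$ and $(y_2,\alpha)$ have the same law, so $\psi(y_1)-\psi(y_2)$ integrates to zero against functions of $(\pi y,\alpha)$. We may therefore also replace $f$ with $\tilde f_r$. Lemma \ref{lem:diff} gives $\|\psi(y_1)-\psi(y_2)\|_+\le o(1)\tau/r$. Thus, up to a negligible term,
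\[
|\mathrm I|\le o(1)(\tau/r)^2L\Xi .
\]

For $\mathrm{II}$, let $v:=H_{\delta r}\nabla\psi$, componentwise, with $\delta\in(0,1)$. By Lemma \ref{lem:diff}, used at scales $\tau$ and $\delta r$,
\[
\|\psi(y_2)-\psi(y)-\tau\alpha\cdot v(y)\|_+\le\big(o(1)+C\omega(\delta)^{1/2}\big)\tau/r .
\]
Each triple $(y,y_i,\alpha)$ has the same law as $(y_i,y,-\alpha)$. Since $\pi y_1=\pi y_2$, it follows that
\[
\EE'\big[\alpha\cdot v(y)(f(y_1)-f(y_2))\big]=-\EE'\big[\tilde f_r(y)\,\alpha\cdot(v(y_1)-v(y_2))\big].
\]
By \eqref{eq:gauss} and Caccioppoli's inequality, $\|v\|_++r^2\|\Delta v\|_+\le C_\delta/r$. For fixed $\delta$, Lemma \ref{lem:diff} applied to $v$ gives $\|\alpha\cdot(v(y_1)-v(y_2))\|_+\le o(1)\tau/r^2$. With \eqref{eq:minus}, we obtain
\[
|\mathrm{II}|\le\big(o(1)+C\omega(\delta)^{1/2}\big)(\tau/r)^2L\Xi .
\]
Since $L\Xi\preceq C$, choosing first $\delta$ and then $\tau/r$ small proves \eqref{eq:goal}.

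\medskip\noindent\textbf{Conclusion.} By \eqref{eq:split}, $\cV\le\frac34\cV+C\cE$. Since $\cV$ is finite, $\cV\le4C\cE$. We let $r_-\to0$ and $r_+\to\infty$.
\end{proof}

\section{Distortion and maps of bounded variation}

\subsection{Lower bounds on distortion}

\begin{lem}\label{lem:nondeg}
Let $\XX$ be a linear model with no rescaled limit bi-Lipschitz equivalent to $\RR^k$. Then there is $c>0$ such that, for every ball $B$ of radius $r$,
\[
\int_B\int\dist^2(x,x')\,V_r(x,\dd x')\,\dd\mass(x)\ge c\,r^2\mass(B).
\]
\end{lem}
\begin{proof}
Otherwise, after rescaling, the integral tends to zero along a sequence of balls $B$ of unit radius and unit measure. Let $y,y''\in\frac18B$ satisfy $\pi y=\pi y''$ and $\dist(y,y'')\ge\tau>0$. By \eqref{eq:lift}, the fibre of each $x\in B_{c\tau}(y)$ meets $B_{\tau/4}(y'')$. By \eqref{eq:fibvol}, the points at distance at least $\tau/4$ from $x$ then have $V_1(x,\cdot)$-measure at least $c_\tau$, for almost every such $x$. This bounds the integral from below in terms of $\tau$.

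Hence the diameters of the fibres in $\frac18B$ tend uniformly to zero. Using \eqref{eq:lift} again, the limit satisfies $\dist(y,y')\le C_0|\pi y-\pi y'|$ near its base point. After a further blow-up at that point, $\pi$ is a bi-Lipschitz map, and it is onto $\RR^k$ by \eqref{eq:lift}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We may assume that $\YY$ is complete and $n$ is large. Take a weak tangent which is a linear model. Lemma \ref{lem:nondeg} applies to it. Each of its finite subsets embeds into the original space with distortion at most $2$. It is therefore enough to find a suitable set of aspect ratio at most $n/2$ in the model.

Let $F$ be a maximal $1$-separated subset of a ball $B_{n/4}(o)$, and suppose that $u_0\colon F\to\YY$ satisfies $\dist\le\rho(u_0,u_0)\le D\dist$. Extend $u_0$ using (F4). Let $\chi$ be a $C/n$-Lipschitz cut-off equal to $1$ on $B_{n/4}(o)$ and to $0$ outside $B_{n/2}(o)$. The map $u(x):=[u_0(o),u_0(x)]_{\chi(x)}$ is $CD$-Lipschitz and constant outside $B_{n/2}(o)$. So we may take $g=CD\mathbf1_{B_{n/2}(o)}$ in Theorem \ref{thm:2}.

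On $B_{n/4}(o)$ we have $\rho(u(x),u(x'))\ge\dist(x,x')-CD$. By Lemma \ref{lem:nondeg} and a covering argument,
\[
\int_{B_{n/8}(o)}\sigma_r^2\,\dd\mass\ge c\,r^2\mass(B_n(o))\qquad\text{for }CD\le r\le n/16 .
\]
Now \eqref{eq:main} gives $\log(n/(CD))\le CD^2$, hence $D\ge c\sqrt{\log n}$. This proves i).

For ii), take $n=e^{1/\epsilon}$. On a set of aspect ratio at most $n$, the identity map between $\dist$ and $\dist^{1-\epsilon}$ has distortion at most $e$.
\end{proof}

\subsection{The endpoint estimate}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We use a Calder\'on--Zygmund argument. Let $\mathcal M$ be the maximal function of $|\mathrm Du|$. By \cite[Proposition 4.3]{BNP}, for $x,y$ in a set $A$ of full measure and for all balls,
\begin{gather*}
\rho(u(x),u(y))\le C\dist(x,y)(\mathcal M(x)+\mathcal M(y)),\\
\inf_{p\in\YY}\int_{B_t(x)}\rho(u,p)\,\dd\mass\le Ct\,|\mathrm Du|(B_{Ct}(x)).
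\end{gather*}
The constants do not depend on the scale, because our hypotheses are global. Let $E$ be the set of Lebesgue points of $u$ in $A$ at which $\mathcal M\le\lambda$. Then $\mass(\XX\setminus E)\le C|\mathrm Du|(\XX)/\lambda$.

By (F4), $u|_E$ has a $C\lambda$-Lipschitz extension $v$. The function $g=C\min\{\mathcal M,\lambda\}$ is admissible for $v$ in Theorem \ref{thm:2}. The weak maximal inequality then gives
\[
\int(\mathcal Sv)^2\,\dd\mass\le C\int g^2\,\dd\mass\le C\lambda|\mathrm Du|(\XX).
\]
Put $\beta:=\rho(u,v)$. Telescoping the Poincar\'e inequality above, we get $\fint_{B_t(y)}\beta\,\dd\mass\le C\lambda t$ for $y\in E$, and hence for $y\in\overline E$. Thus $\beta=0$ almost everywhere on $\overline E$, and a Whitney covering yields
\[
\int_{\XX\setminus\overline E}\frac{\beta}{\dist(\cdot,E)}\,\dd\mass\le C\lambda\,\mass(\XX\setminus E)\le C|\mathrm Du|(\XX).
\]
By \eqref{eq:fibvol}, $V_r\beta\le CV_{r'}\beta$ for $r\le r'\le2r$. Consequently, on $E$,
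\[
\mathcal Su\le\mathcal Sv+C\int_0^\infty V_r\beta\,\frac{\dd r}{r^2}.
\]
The kernel $V_r$ maps $\mass|_E$ to a measure bounded by $C\mass$ and supported in $\{\dist(\cdot,E)\le r\}$. So the last term has integral at most $C|\mathrm Du|(\XX)$ over $E$. Chebyshev's inequality concludes the proof.
\end{proof}

\end{document}
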